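\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\Frob}{\operatorname{Frob}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}

\title[Geometrically Pro-$3$ Birational Sections]{Geometrically Pro-$3$ Birational Sections\\ over Totally Real Fields}
\author{Claude}
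\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the geometrically pro-$3$ birational section conjecture for varieties of any dimension over totally real number fields. In particular, a smooth proper variety over such a field has a rational point if and only if the geometrically pronilpotent Galois group of its function field admits a section. A pro-$3$ section does not come with local points away from $3$. We replace them by a set of primes produced by Artin reciprocity, which is large enough to control the coefficient field of a Galois representation attached to the section by the Shimura curve of discriminant $6$. Modularity and the Serre--Tate theorem then yield the rational point.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $X$ be a proper variety over a number field $K$. The birational form of Grothendieck's section conjecture predicts that every section of $G_{K(X)}\to G_K$ is centered at a $K$-rational point of $X$. For curves over $p$-adic fields this is a theorem of Koenigsmann \cite{Koe05}, and Pop \cite{Pop10,Pop17} showed that small pro-$p$ quotients already suffice there. Over number fields, the results in the literature have additional hypotheses. These are local conditions on the section \cite{Hos14,Sti15}, conditions on an associated Galois representation \cite{Hos14,Ste26}, or birational liftability after adjoining an indeterminate \cite{Bre24,Pop26}.

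It is natural to ask how small a quotient of the geometric Galois group still detects rational points. The abelian quotient is too small, since every curve of index $1$ has a geometrically abelian birational section \cite{EW10}. Choi \cite{Cho26} studied what abelian sections detect in higher dimensions, and proposed the geometrically nilpotent quotients as the next case. There is reason for caution: the geometrically pro-$p$ section conjecture for proper curves over number fields is false \cite{Hos10}.

We show that over totally real fields the pronilpotent birational quotient detects the rational points themselves. Write $G_{K(X)}^{(3)}$ for the quotient of $G_{K(X)}$ that fits into the extension
\[1\to G_{\Kb(X)}(3)\to G_{K(X)}^{(3)}\to G_K\to 1,\]
where $G(3)$ denotes the maximal pro-$3$ quotient of $G$. Define $G_{K(X)}^{(\mathrm{nil})}$ in the same way with the maximal pronilpotent quotient. We call a valuation \textit{$K$-rational} if it is trivial on $K$ and has residue field $K$.

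\begin{thm}\label{thm:main}
Let $X$ be a variety over a totally real number field $K$. For every section $s:G_K\to G_{K(X)}^{(3)}$ there is a unique $K$-rational valuation of $K(X)$ such that $s(G_K)$ lies in a decomposition group above it.
\end{thm}

For a curve, such a valuation is the same as a rational point of the smooth compactification.

\begin{cor}\label{cor:points}
For a smooth proper variety $X$ over a totally real number field $K$, the following are equivalent:
\begin{enumerate}
\item $X(K)\neq\emptyset$.
\item $G_{K(X)}^{(\mathrm{nil})}\to G_K$ admits a section.
\item $G_{K(X)}^{(3)}\to G_K$ admits a section.
\end{enumerate}
\end{cor}

No local condition is imposed on the section, and no finiteness of Tate--Shafarevich groups is assumed. Following \cite{Koe05}, we replace the section by its fixed field. Call a field \textit{$3$-closed} if it has no Galois extension of degree $3$. Theorem \ref{thm:main} follows from a statement about fields.

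\begin{thm}\label{thm:field}
Let $K$ be a totally real number field and let $F/K$ be a regular extension such that $F\Kb$ is $3$-closed. Then $F$ has a unique $K$-rational valuation.
\end{thm}

This also gives Theorem \ref{thm:main} for the pro-$\mathcal C$ birational sections of \cite{Hos14}, for every full formation $\mathcal C$ containing $\Z/3$. Examples are the solvable groups, the groups of odd order, and all finite groups.

The idea of evaluating a family of abelian varieties on a birational section is due to Hoshi \cite{Hos14} and Stix \cite{Sti15}, who use the Legendre family. Modularity was brought to descent problems by Helm and Voloch \cite{HV11}; see also \cite{BG19}. The closest earlier work is that of Steklov \cite{Ste26}, who reduces the profinite birational conjecture over $\Q$ to the finite ramification of the Legendre representation. We obtain finite ramification by using a compact Shimura curve. Compact orbifolds play the same role for rational points in \cite{DG95}, and are combined with modularity in \cite{Alp21}.

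The main difficulty is specific to the pro-$3$ problem. A profinite birational section has a local point at every place, so the associated representations have algebraic Frobenius traces and form a compatible system. A pro-$3$ section gives only a $3$-adic representation. At a prime not above $3$ it gives a valuation whose residue field may be transcendental (cf.\ \cite{PS17}), and then nothing is known about the trace. Modularity still produces an abelian variety, but with an uncontrolled coefficient field. We show by reciprocity that every nontrivial cubic character is nonzero at infinitely many primes where the section does specialize to a closed point (Proposition \ref{prop:reciprocity}). This suffices to identify the whole Tate module of the abelian variety (Theorem \ref{thm:motive}). It then remains to compare it with a member of the family at a single place above $3$.

The prime $3$ is dictated by the family: we need a rational base, pro-$3$ geometric monodromy and an irreducible residual representation at the same time. We do not prove the analogous statement for other primes, or for fields with a complex place.

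The paper is organized as follows. Section \ref{sec:val} constructs the valuations and proves the reciprocity statement. Section \ref{sec:family} constructs the family of abelian varieties. In Section \ref{sec:rep} we evaluate this family on $F$ and apply modularity. The main theorems are proved in Section \ref{sec:proof}.

\subsection{Notations and Conventions}\label{subsec:notation}

Varieties are geometrically integral, and homomorphisms of profinite groups are continuous. Throughout, $K$ is a totally real number field and $L=K(\zeta_3)$. For a valuation $w$ we write $\cO_w$ and $\mathfrak m_w$ for its ring and maximal ideal, and $G_w\supseteq I_w$ for decomposition and inertia groups. The residue field at a prime $\fl$ of a number field is $k_\fl$.

For a number field $E$, an \textit{$E$-abelian variety} is an abelian variety $A$ of dimension $[E:\Q]$ with a homomorphism $E\to\operatorname{End}(A)\otimes\Q$ defined over the base field. For $\ell$ invertible in the base field, the rational Tate module $V_\ell$ of a semi-abelian variety with an action of $E$ is free over $E\otimes\Q_\ell$. So every $\tau:E\to\Qb_\ell$ gives a two-dimensional representation $r_{A,\tau}$. Over a finite field, the characteristic polynomial of Frobenius on $r_{A,\tau}$ is $\tau(Q)$, where $Q\in E[T]$ is independent of $\tau$ (cf.\ \cite[Chapter II]{Rib76}). For $E\subseteq E'$, the $E'$-abelian variety $A\otimes_EE'$ is isogenous to a power of $A$.

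We often use the following consequence of Schur's lemma. If two representations are isomorphic and absolutely irreducible on an open normal subgroup, then they differ by a character of finite order.

\section{Valuations and reciprocity}\label{sec:val}

In this section $F$ is as in Theorem \ref{thm:field}, and $\Omega=F\Kb$. For every algebraic extension $M/K$ we have $\Gal(\Omega/FM)=G_M$.

\begin{lem}\label{lem:kummer}
A homomorphism from $G_{FM}$ under which $G_\Omega$ has pro-$3$ image factors through $G_M$. In particular $G_{FM}(3)=G_M(3)$. Moreover, $M^\times/M^{\times3}\to(FM)^\times/(FM)^{\times3}$ is bijective.
\end{lem}

\begin{proof}
The group $G_\Omega$ has no nontrivial pro-$3$ quotient, which gives the first two assertions. It also gives $H^1(\Omega,\mu_3)=0$, and the last assertion follows from inflation-restriction and Kummer theory.
\end{proof}

We use two results that recover valuations from pro-$p$ Galois groups.

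\begin{thm}\label{thm:valuations}
Let $p$ be an odd prime.
\begin{enumerate}
\item (\cite[Theorem B]{Pop10}) Let $k$ be a $p$-adically closed field containing $\mu_p$, and let $k'/k$ be a regular extension of transcendence degree $1$ such that $G_{k'}(p)\to G_k(p)$ has a section. Then the valuation of $k$ extends to a $p$-adic valuation of $k'$ of the same $p$-adic rank.
\item (\cite{EK98}) Let $k$ be a field containing a primitive $p$th root of unity, with $|k^\times/k^{\times p}|\geq p^2$. If $G_k(p)$ has a nontrivial closed abelian normal subgroup, then $k$ has a $p$-henselian valuation whose value group is not $p$-divisible.
\end{enumerate}
\end{thm}

\begin{prop}\label{prop:wild}
Assume that $F/K$ has transcendence degree $1$. For every finite extension $M/L$ and every place $v\mid3$ of $M$, there is a place $\psi_v:FM\to M_v\cup\{\infty\}$ that is the identity on $M$.
\end{prop}

\begin{proof}
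The henselization $M^h\subseteq\Kb$ at $v$ is $3$-adically closed. By Lemma \ref{lem:kummer}, Theorem \ref{thm:valuations}(1) applies to $FM^h/M^h$ and gives a valuation $w$. Equality of ranks implies $\cO_w/3^n=\cO_{M_v}/3^n$ for all $n$. The resulting homomorphism $\cO_w[1/3]\to M_v$ defines the place.
\end{proof}

\begin{prop}\label{prop:tame}
Let $M/L$ be finite and let $\fl\nmid3$ be a prime of $M$, with uniformizer $\pi$. The $\fl$-adic valuation extends to a valuation $w=w_\fl$ of $FM$ with the following properties.
\begin{enumerate}
\item $w(\pi)$ is not divisible by $3$ in the value group.
\item Every element of $M^\times\cap(1+\mathfrak m_w)(FM)^{\times3}$ is a cube in $M_\fl$.
\item The residue field of $w$ does not contain the cubic extension of $k_\fl$.
\end{enumerate}
In particular, $I_w\to I_\fl(3)\simeq\Z_3$ and $G_w\to G_{k_\fl}(3)\simeq\Z_3$ are surjective.
\end{prop}

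\begin{proof}
Let $M^h$ be the henselization at $\fl$. We have $G_{FM^h}(3)=G_{M^h}(3)\simeq\Z_3\rtimes\Z_3$. By Theorem \ref{thm:valuations}(2), $FM^h$ has a $3$-henselian valuation $w$ whose value group is not $3$-divisible. By Lemma \ref{lem:kummer}, this value group is generated modulo $3$ by the values of elements of $M^h$. Every valuation of $M^h$ other than the $\fl$-adic one has divisible value group. Indeed, if it is nontrivial, then it is independent of the $\fl$-adic valuation, so its henselization is algebraically closed by F.~K.~Schmidt's theorem. Hence $w$ extends the $\fl$-adic valuation, and (1) holds.

Since $w$ is $3$-henselian of residue characteristic different from $3$, the elements of $1+\mathfrak m_w$ are cubes in $FM^h$. As $M^h$ is algebraically closed in $FM^h$, we get (2). Since $\mu_3\subseteq k_\fl$, (2) implies (3). These properties pass to the restriction of $w$ to $FM$. By (1) and (3), the two maps in the last assertion are surjective modulo $3$, hence surjective.
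\end{proof}

For the rest of the section, assume that $F/K$ has transcendence degree $1$. We fix $\psi_v$ and $w_\fl$ for every finite extension $M/L$. No compatibility between these choices is needed.

\begin{defn}
An element $f\in F\setminus K$ \textbf{specializes} at a prime $\fl\nmid3$ of $M$ if its residue at $w_\fl$ is either $\infty$ or algebraic over $k_\fl$.
\end{defn}

\begin{prop}\label{prop:reciprocity}
Let $f\in F\setminus K$, let $M/L$ be finite, and let $\chi:G_M\to\Z/3$ be a nonzero character. Then $f$ specializes at infinitely many primes $\fl$ of $M$ with $\chi(\Frob_\fl)\neq0$.
\end{prop}

\begin{proof}
Suppose there are only finitely many such primes. Let $S$ be a finite set containing them, the primes above $3$, and the primes where $\chi$ ramifies. We will construct an element of $M^\times$ that violates the reciprocity law for $\chi$.

Choose $a_0\in\cO_M$ such that $\psi_v(f)\neq a_0$ for all $v\mid3$, and such that for every other $\fl\in S$ the value $w_\fl(f-a_0)$ is at most the value of some element of $M^\times$. This is possible because each prime in $S$ excludes at most one $a_0$. By Chebotarev's theorem there is $\fl_0\notin S$ with $\chi(\Frob_{\fl_0})\neq0$. By strong approximation, choose $a\in M$ that is very close to $a_0$ at $S$, has a simple pole at $\fl_0$, and is integral at all other primes. By Lemma \ref{lem:kummer} we can write
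\[g:=\frac{f-a}{f-a_0}=1+\frac{a_0-a}{f-a_0}=mh^3,\qquad m\in M^\times,\quad h\in(FM)^\times.\]

For $v\mid3$, the value $\psi_v(g)$ is close to $1$, so $m$ is a cube in $M_v$. For the other primes $\fl\in S$ we have $g\in1+\mathfrak m_{w_\fl}$, so $m$ is a cube in $M_\fl$ by Proposition \ref{prop:tame}(2). The archimedean places are complex. Artin reciprocity therefore gives
\begin{equation}\label{eqn:artin}
\sum_{\fl\notin S}\operatorname{ord}_\fl(m)\,\chi(\Frob_\fl)=0.
\end{equation}
If $\fl\notin S$ and $\chi(\Frob_\fl)\neq0$, then $f$ has transcendental residue at $w_\fl$. Hence $w_\fl(g)=\min(0,w_\fl(a))$, and Proposition \ref{prop:tame}(1) gives
\[\operatorname{ord}_\fl(m)\equiv\min(0,\operatorname{ord}_\fl(a))\pmod 3.\]
So the sum in \eqref{eqn:artin} equals $-\chi(\Frob_{\fl_0})\neq0$, a contradiction.
\end{proof}

The following consequence is our substitute for the Chebotarev density theorem.

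\begin{cor}\label{cor:density}
Let $f\in F\setminus K$, let $M_1/L$ be finite, and let $\Gamma$ be a finitely ramified pro-$3$ quotient of $G_{M_1}$. Let $Z\subseteq\Gamma$ be a closed subset that contains $1$ and is stable under conjugation and under taking powers. Suppose that for every finite extension $M/M_1$ we have $\Frob_\fl\in Z$ for all but finitely many of the primes $\fl$ of $M$ at which $f$ specializes. Then $Z=\Gamma$.
\end{cor}

\begin{proof}
Suppose that $\gamma\notin Z$. Choose an open normal subgroup $\Gamma'$ with $\gamma\Gamma'\cap Z=\emptyset$, and put $H=\langle\gamma\rangle\Gamma'$. Since $1\in Z$, the group $H/\Gamma'$ is a nontrivial cyclic $3$-group. Let $\chi$ be a character of it of order $3$. An element $h\in H$ with $\chi(h)\neq0$ generates $H/\Gamma'$, so some power of $h$ lies in $\gamma\Gamma'$, and therefore $h\notin Z$. Proposition \ref{prop:reciprocity}, applied to $\chi$ and the fixed field of $H$, now contradicts the hypothesis.
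\end{proof}

\section{A family with pro-$3$ monodromy}\label{sec:family}

This section does not involve $F$. Its purpose is to construct the following family.

\begin{thm}\label{thm:family}
There exist an open subset $Y\subseteq\mathbb A^1_K$ containing $0$, a number field $E$ with an embedding $\iota:E\to\Qb_3$, and an $E$-abelian scheme $\cA\to Y$ with the following properties. For $\tau:E\to\Qb_3$, write $r_\tau$ for the associated representation of $\pi_1(Y)$, and put $r_0=r_{\cA_0,\iota}$.
\begin{enumerate}
\item The $r_\tau$ have isomorphic projectivizations and isomorphic restrictions to $\pi_1(Y_{\Kb})$. The image $P$ of $\pi_1(Y_{\Kb})$ is a Zariski dense pro-$3$ subgroup of $\SL_2$ with no nontrivial unipotent element.
\item The representation $r_0$ is totally odd and is irreducible on every open subgroup of $G_K$. Its determinant is the cyclotomic character times a character of finite order. It is residually irreducible on $G_L$, and on $G_\fq$ for some prime $\fq\nmid3$ of $K$.
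\item There are a place $v_0\mid3$ of $L$ and a neighborhood $W$ of $0$ in $Y(L_{v_0})$ such that $r_{\cA_x,\tau}$ is an irreducible representation of $G_{L_{v_0}}$ for all $x\in W$ and all $\tau:E\to\Qb_2$.
\end{enumerate}
\end{thm}

We first recall the Shimura curve; see \cite[Sections 2 and 3.1]{Elk98}. Let $D$ be the quaternion algebra over $\Q$ of discriminant $6$, with maximal order $\cO_D$. Let $\Lambda\subseteq D^\times/\Q^\times$ be the image of the group of elements of positive reduced norm that normalize $\cO_D$. Every element of $\Lambda$ has a representative of reduced norm $1$, $2$, $3$ or $6$. The group $\Lambda$ is the $(2,4,6)$ triangle group, and the canonical model of the associated curve is $\PP^1_\Q$, with three rational elliptic points. Let $U$ be their complement.

The curve classifies abelian surfaces $A$ with an action of $\cO_D$, up to the isogenies $A\to A/A[\mathfrak a]$ for two-sided ideals $\mathfrak a$. Suppose that $A/\overline k$ represents a point of $U(k)$. For $\sigma\in G_k$ there is such an isogeny $\mu_\sigma:{}^\sigma\!A\to A$, unique up to $\Q^\times$, and $\mu_\sigma\circ\sigma$ is a $D$-linear automorphism of $V_\ell A$. This defines representations
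\[\rho_\ell:\pi_1(U)\to D_\ell^\times/\Q_\ell^\times\subseteq\mathrm{PGL}_2(\Qb_\ell).\]
On the topological fundamental group, $\rho_\ell$ is the natural surjection onto $\Lambda$.

We also use Serre's form of Hilbert irreducibility \cite[Section 10.6]{Ser89}. For an $\ell$-adic representation of the fundamental group of an open subset of $\PP^1$ over a number field, the specialization at every rational point outside a thin set has the same image as the representation itself.

\begin{proof}[Proof of Theorem \ref{thm:family}]
For $\ell=2,3$, the group $D_\ell^\times/\Q_\ell^\times$ is an extension of a finite group by a pro-$\ell$ group, and the finite group defines a cover of genus $0$. A twist of the cover for $\ell=3$ will be $Y$, and the cover for $\ell=2$ will give (3).

\textbf{Step 1. Two covers of genus $0$.} For $\ell=2,3$, let $\mathfrak P_\ell$ be the maximal ideal of the maximal order of the division algebra $D_\ell$. Let $P_\ell$ be the image of $1+\mathfrak P_\ell$ in $D_\ell^\times/\Q_\ell^\times$. It is a normal pro-$\ell$ subgroup with quotient
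\[\Delta_\ell=(\F_{\ell^2}^\times/\F_\ell^\times)\rtimes\Z/2.\]
This is a dihedral group of order $2(\ell+1)$, in which uniformizers map to reflections.

The generators of $\Lambda$ of orders $4$ and $6$ are represented by elements of the form $1+\zeta_4$ and $1+\zeta_6$, of reduced norms $2$ and $3$. In $\Delta_3$ they map to a rotation of order $4$ and a reflection. In $\Delta_2$ they map to a reflection and a rotation of order $3$. So $\Lambda$ surjects onto both groups. The resulting covers of $U$ are geometrically connected, with ramification indices $(2,4,2)$ for $\Delta_3$ and $(2,2,3)$ for $\Delta_2$. Both have genus $0$.

\textbf{Step 2. The base point.} Fix a place $v\mid3$ of $K$ and a place $v_0\mid v$ of $L$. Choose a quadratic extension $k/K_v$ different from $K_v(\zeta_3)$. The minus part of its group of principal units has positive $\Z_3$-rank, so local class field theory embeds $k$ in an $S_3$-extension of $K_v$. We obtain $\varphi:G_{K_v}\to\Delta_2$ that is surjective on $G_{L_{v_0}}$. The twist of the $\Delta_2$-cover by $\varphi$ has genus $0$, and it has a divisor of degree $3$ above the elliptic point of order $2$. It is therefore rational. So there is a nonempty open set of points of $U(K_v)$ at which the $\Delta_2$-cover specializes to $\varphi$.

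Next, choose a prime $\fq\nmid 6$ of $K$ of good reduction for the $\Delta_3$-cover, with $N\fq\equiv3\pmod4$. Consider the open set of points of $U(K_\fq)$ that meet the elliptic point of order $4$ with multiplicity one modulo $\fq$. At such a point, the image of inertia in $\Delta_3$ is cyclic of order $4$, and Frobenius inverts it. Hence $G_\fq$ surjects onto $\Delta_3$.

A thin subset of $\PP^1(L)$ meets $\PP^1(K)$ in a thin set, and the complement of a thin set satisfies weak approximation \cite[Chapter 3]{Ser92}. So we can choose $b\in U(K)$ in both open sets, such that $\rho_3(s_b(G_L))=\rho_3(\pi_1(U_L))$. Here $s_b$ is the section defined by $b$.

\textbf{Step 3. The curve and a linear representation.} Let $Y\to U_K$ be the cover corresponding to the subgroup
\[\ker\bigl(\pi_1(U_{\Kb})\to\Delta_3\bigr)\cdot s_b(G_K).\]
It has genus $0$ and a rational point above $b$. Choose a coordinate that vanishes at this point, and remove $\infty$ from $Y$ if necessary.

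Let $\widetilde P$ be the group of elements of reduced norm $1$ in $1+\mathfrak P_3$. Since $1+3\Z_3$ is uniquely $2$-divisible, $\widetilde P\to P_3$ is an isomorphism, and it commutes with conjugation by $D_3^\times$. So the restriction of $\rho_3$ to $\pi_1(Y_{\Kb})$ lifts canonically to $r^{\mathrm{geo}}:\pi_1(Y_{\Kb})\to\widetilde P$. Its image is Zariski dense, because $\Lambda\cap P_3$ has finite index in $\Lambda$. It contains no nontrivial unipotent element, because $D_3$ is a division algebra.

The traces of $r^{\mathrm{geo}}$ on the topological fundamental group are rational. Indeed, $2$, $3$ and $6$ are not squares in $\Q_3$. So every element of $\Lambda\cap P_3$ has a representative $\gamma\in D$ of reduced norm $1$, and its lift to $\widetilde P$ is $\pm\gamma$.

By Tate's theorem \cite[Section 6]{Ser77}, $\rho_3\circ s_b$ lifts to $r_0:G_K\to\GL_2(\Qb_3)$. Every $3$-adic character is a square up to a character of finite order. After twisting, we may thus assume that $\det r_0$ is cyclotomic up to finite order. Together, $r^{\mathrm{geo}}$ and $r_0$ define a lift $r$ of $\rho_3$ on $\pi_1(Y)=\pi_1(Y_{\Kb})\rtimes G_K$.

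\textbf{Step 4. The abelian scheme.} We use restriction of scalars, as in Ribet's treatment of $\Q$-curves \cite{Rib92}. Let $A$ be an abelian surface representing the generic point, defined with its $\cO_D$-action over a finite extension $\mathcal K$ of $K(Y)$. Then $V_3A\otimes\Qb_3$ is the sum of two copies of a lift of $\rho_3|_{G_{\mathcal K}}$ with cyclotomic determinant. This lift differs from $r$ by a character of finite order, which we make trivial by enlarging $\mathcal K$. So $r$ occurs in $V_3C\otimes\Qb_3$, where $C=\operatorname{Res}_{\mathcal K/K(Y)}A$.

By Faltings' theorems over finitely generated fields \cite[Chapter VI]{FW84}, $V_3C$ is semisimple with commutant $\operatorname{End}(C)\otimes\Q_3$. Choose a number field $E$ that splits $\operatorname{End}(C)\otimes\Q$, and an embedding $\iota:E\to\Qb_3$. Some primitive idempotent $e\in\operatorname{End}(C)\otimes E$ cuts out $r$. Then $\cA=e(C\otimes_\Q E)$ is an $E$-abelian variety over $K(Y)$ with $r_\iota=r$.

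Over a dense open subset of $Y$, the Betti homology of $\cA$ is a local system of rank $2$ over $E$. Its $\iota$-component is $r^{\mathrm{geo}}$, so it is absolutely irreducible with rational traces. Hence every $r_\tau$ is geometrically isomorphic to $r^{\mathrm{geo}}$. By the N\'eron--Ogg--Shafarevich criterion, $\cA$ extends to an abelian scheme over $Y$.

\textbf{Step 5. Verification.} The geometric generic fiber of $\cA$ is isogenous to a power of the simple surface $A$. So for $\ell=2,3$ and any $\tau:E\to\Qb_\ell$, the projectivization of the $\tau$-component of $V_\ell\cA$ agrees with $\rho_\ell$ on an open normal subgroup. The image of this subgroup has trivial centralizer in $\mathrm{PGL}_2$, so the two agree everywhere. This completes (1).

The image of a residually reducible two-dimensional $\ell$-adic representation is an extension of an abelian group by a pro-$\ell$ group. It therefore cannot have $\Delta_\ell$ as a quotient. With Step 2, this gives the residual irreducibility in (2). It also gives (3), since surjectivity onto $\Delta_2$ is an open condition on $x$. The projective image of $r_0$ is Zariski dense by the choice of $b$, so $r_0$ is irreducible on open subgroups. Finally, a complex conjugation acts $E$-linearly on $H_1(\cA_0(\mathbb C),\Q)$, and it is not $\pm1$ because it is antiholomorphic. So its determinant is $-1$.
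\end{proof}

We will need to know that certain fibers of this family are not isogenous.

\begin{lem}\label{lem:nonisogenous}
Let $\alpha,\alpha'\in\Kb^\times$ be such that $\alpha/\alpha'$ is not a root of unity, and let $n_0\geq1$. There is a nonzero multiple $n$ of $n_0$ such that $n\alpha,n\alpha'\in Y(\Kb)$, and $\cA_{n\alpha}$ and $\cA_{n\alpha'}$ are not isogenous over $\Kb$.
\end{lem}

\begin{proof}
Pull back $V_3\cA$ along $T\mapsto\alpha T$ and $T\mapsto\alpha'T$, and consider the sum of the two local systems on an open subset of the line over $K(\alpha,\alpha')$. By Serre's theorem, there is a nonzero multiple $n$ of $n_0$ at which the specialization has full image. Suppose that the two fibers at $n$ are isogenous. Then the two pullbacks of $r^{\mathrm{geo}}$ are isomorphic on an open normal subgroup, so they differ by a character. This character has order at most $2$, by comparing determinants. It also factors through a subgroup of $P\times P$, so it is trivial.

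Let $\Sigma\subseteq\PP^1(\Kb)$ be the finite set of points where $r^{\mathrm{geo}}$ ramifies. We have shown that $\alpha^{-1}\Sigma=\alpha'^{-1}\Sigma$. Since $P$ is not abelian, $\Sigma$ contains a point other than $0$ and $\infty$. Hence $\alpha/\alpha'$ is a root of unity, a contradiction.
\end{proof}

\section{Galois representations and modularity}\label{sec:rep}

In this section $F$ is as in Theorem \ref{thm:field} and has transcendence degree $1$ over $K$. Fix a family as in Theorem \ref{thm:family}. Fix also a multiple $N$ of $6$ such that $\cA$ extends to an $E$-abelian scheme over an open subscheme $\cY\subseteq\mathbb A^1_{\cO_K[1/N]}$ containing the zero section.

An element $f\in F\setminus K$ is a point of $Y(F)$. The group $G_\Omega$ acts on $V_f:=V_3\cA_f$ through $P$. By Lemma \ref{lem:kummer}, $V_f$ is therefore a representation of $G_K$. We denote its components by $r_{f,\tau}$. The goal of this section is Theorem \ref{thm:motive}, which realizes $V_f$ as the Tate module of an abelian variety over $K$ for suitable $f$.

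Let $\mathcal G$ be the image of $\pi_1(Y)$ acting on $V_0:=V_3\cA_0$. The representations $V_f$ and $V_0$ are given by homomorphisms $\phi_f,\phi_0:G_K\to\mathcal G$, and by construction
\begin{equation}\label{eqn:modP}
\phi_f\equiv\phi_0\pmod P.
\end{equation}
Since $P$ is a normal pro-$3$ subgroup of determinant $1$, the representations $r_{f,\tau}$ and $r_{\cA_0,\tau}$ have the same determinant and the same semisimplified reduction.

We begin with three lemmas on the local behavior of $V_f$.

\begin{lem}\label{lem:at3}
Let $v\mid3$ be a place of $L$, and suppose that $x=\psi_v(f)$ lies in $Y(L_v)$. Then $V_f\simeq V_3\cA_x$ as $(E\otimes\Q_3)[G_{L_v}]$-modules.
\end{lem}

\begin{proof}
Let $R\subseteq FL$ be the valuation ring of $\psi_v$. Then $L\subseteq R$ and $f\in Y(R)$. Since $R$ is normal, $G_{FL}\to\pi_1(\operatorname{Spec}R)$ is surjective. So the local system $f^*V_3\cA$ on $\operatorname{Spec}R$ is the pullback of $V_f$ from $\operatorname{Spec}L$. Now pull back along $R\to L_v$.
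\end{proof}

\begin{lem}\label{lem:traces}
The representation $V_f$ is finitely ramified. Moreover, there is a finite extension $M_1/L$ such that $\phi_f(G_{M_1})$ is pro-$3$ and the following holds for every finite extension $M/M_1$. For all but finitely many primes $\fl$ of $M$ at which $f$ specializes, there are an integer $d$ prime to $3$ and a polynomial $Q\in E[T]$ such that $r_{f,\tau}(\Frob_\fl^d)$ has characteristic polynomial $\tau(Q)$ for every $\tau$.
\end{lem}

\begin{proof}
Let $C\to\PP^1_{\Kb}$ be the smooth compactification of the minimal connected cover of $Y_{\Kb}$ that trivializes $\cA[3]$. Its Galois group is a $3$-group, so $f$ lifts to $\tilde f\in C(\Omega)$. The local monodromies of $\cA$ are quasi-unipotent, so they have finite order by Theorem \ref{thm:family}(1). On $C$ they are trivial modulo $3$, and hence trivial. Thus $\cA$ extends to an abelian scheme over all of $C$.

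Choose $M_1$ such that $C$ and the trivialization of $\cA[3]$ are defined over $M_1$, and $\tilde f\in C(FM_1)$. Then $\phi_f(G_{M_1})$ is pro-$3$. For some multiple $N_1$ of $N$, the cover extends to a finite morphism $\mathcal C\to\PP^1$ over $\cO_{M_1}[1/N_1]$, and $\cA$ extends to $\mathcal C$ with its $E$-action and its level structure.

Let $\fl\nmid N_1$ be a prime of $M$, and put $w=w_\fl$. By properness, $\tilde f\in\mathcal C(\cO_w)$, so $I_w$ acts trivially on $V_f$. The group $I_\fl$ acts through $I_\fl(3)$, onto which $I_w$ surjects. Hence $V_f$ is unramified at $\fl$. Taking $M=M_1$ proves the first assertion.

Suppose that $f$ specializes at $\fl$. Then the reduction of $\tilde f$ is a point $c\in\mathcal C(k')$, where $k'\supseteq k_\fl$ is a finite subfield of the residue field of $w$. By Proposition \ref{prop:tame}(3), $d=[k':k_\fl]$ is prime to $3$ and $G_w$ surjects onto $G_{k'}(3)$. Specialization identifies $V_f$ with $V_3\cA_c$ as a $G_w$-module with an action of $E$. The groups $G_{k_\fl}$ and $G_{k'}$ act on these two modules through their pro-$3$ quotients. So $\Frob_\fl^d$ acts on $V_f$ as the Frobenius of $k'$ acts on $V_3\cA_c$. We take for $Q$ the characteristic polynomial of the latter.
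\end{proof}

The valuation $w_\fl$ directly controls only the $3$-part of a Frobenius element. The next lemma recovers the remaining part from \eqref{eqn:modP}.

\begin{lem}\label{lem:constancy}
Let $\fl\nmid N$ be a prime of $L$ with $w_\fl(f)>0$. Then $V_f\simeq V_0$ as $(E\otimes\Q_3)[G_\fl]$-modules.
\end{lem}

\begin{proof}
Let $\phi:\pi_1(\cY)\to\mathcal G$ be the monodromy representation. Regard $\phi_0$ as a homomorphism on $\pi_1(\cY)$ via the projection to $\operatorname{Spec}\cO_K[1/N]$. The two agree modulo $P$, so the action
\[g\cdot u=\phi(g)\,u\,\phi_0(g)^{-1},\qquad u\in P,\]
defines a profinite \'etale cover of $\cY$. The element $u=1$ gives a section of this cover above the zero section. Put $w=w_\fl$. The points $f,0\in\cY(\cO_w)$ have the same reduction, so the cover has a section above $f$ over the henselization of $\cO_w$. After conjugating $\phi_f$ by an element of $P$, we may therefore assume that $\phi_f=\phi_0$ on the image of $G_w$ in $G_\fl$.

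Since $\phi_0$ is unramified at $\fl$, we have $\phi_f(I_\fl)\subseteq P$. As $I_w$ surjects onto $I_\fl(3)$, it follows that $\phi_f$ is unramified too. Write $G_{k_\fl}=\Z_3\times\Z'$, where $\Z'=\prod_{p\neq3}\Z_p$. The image of $G_w$ contains $\Z_3$, so $\phi_f=\phi_0$ on $\Z_3$. On $\Z'$, the map $g\mapsto\phi_f(g)\phi_0(g)^{-1}$ is then a cocycle with values in the centralizer of $\phi_0(\Z_3)$ in $P$. This centralizer is a pro-$3$ group, so the cocycle is a coboundary by the Schur--Zassenhaus theorem. Thus $\phi_f$ and $\phi_0$ are $P$-conjugate on $G_\fl$.
\end{proof}

There are finitely many nontrivial quadratic characters $\varepsilon$ of $G_L$ that are unramified outside $N$. For each of them, $r_0|_{G_L}\not\simeq r_0|_{G_L}\otimes\varepsilon$ by Theorem \ref{thm:family}(2). So we can fix a prime $\fl_\varepsilon\nmid N$ of $L$ with
\[\varepsilon(\Frob_{\fl_\varepsilon})=-1,\qquad\operatorname{tr}r_0(\Frob_{\fl_\varepsilon})\neq0.\]
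These choices do not depend on $f$.

\begin{defn}
An element $f\in F\setminus K$ is \textbf{admissible} if $w_{\fl_\varepsilon}(f)>0$ for every $\varepsilon$, if $\psi_v(f)\in Y(L_v)$ for every place $v\mid3$ of $L$, and if $\psi_{v_0}(f)\in W$.
\end{defn}

The automorphic input is the following case of the Fontaine--Mazur conjecture.

\begin{thm}\label{thm:FM}
(\cite[Corollary 1.1.2(4)]{Sno09}) Let $r:G_K\to\GL_2(\Qb_3)$ be finitely ramified and totally odd. Assume that $r$ is de Rham above $3$ with Hodge--Tate weights in $\{0,1\}$, and that $\det r$ is the cyclotomic character (of weight $1$) times a character of finite order. Assume also that $r$ is residually irreducible on $G_L$ and is indecomposable at some prime not above $3$. Then $r\simeq r_{B,\iota}$ for some number field $E'$, some $E'$-abelian variety $B$ over $K$, and some $\iota:E'\to\Qb_3$.
\end{thm}

In our application the residual representation has dihedral projective image, and $r$ is irreducible at $\fq$. This case also follows from the modularity lifting theorems of Kisin and Gee (see \cite{Kis09} and \cite[Th\'eor\`eme 3.2.2]{BD14}), together with the Jacquet--Langlands correspondence and \cite{Car86}.

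\begin{thm}\label{thm:motive}
Let $f$ be admissible. There exist a finite extension $E'/E$ and an $E'$-abelian variety $B$ over $K$ such that
\[V_3B\simeq V_f\otimes_EE'\]
as $(E'\otimes\Q_3)[G_L]$-modules.
\end{thm}

\begin{proof}
Modularity identifies one component of each side. We show that the other components agree up to twists, and then that the twists are trivial.

\textbf{Step 1. Modularity.} The representation $r_{f,\iota}$ is finitely ramified by Lemma \ref{lem:traces}. It is de Rham with weights in $\{0,1\}$ by Lemma \ref{lem:at3}. The other hypotheses of Theorem \ref{thm:FM} follow from \eqref{eqn:modP} and Theorem \ref{thm:family}(2). We obtain $B$ with $r_{B,\iota}\simeq r_{f,\iota}$. After enlarging $E'$, we may assume that $E\subseteq E'$ compatibly with $\iota$. For $\tau:E'\to\Qb_3$, we write $r_{f,\tau}$ for $r_{f,\tau|_E}$.

\textbf{Step 2. Irreducibility on open subgroups.} Suppose that $r_{f,\iota}$ is reducible on an open normal subgroup of $G_L$. It is irreducible on $G_L$, and its Hodge--Tate weights are distinct because of its determinant. By Clifford theory, its restriction to $G_L$ is induced from the kernel of a quadratic character $\varepsilon$. Its trace therefore vanishes wherever $\varepsilon=-1$.

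For $\fl\nmid N$, inertia acts through $P$, whose elements have nonzero trace. So $\varepsilon$ is unramified outside $N$. But the trace of $\Frob_{\fl_\varepsilon}$ is nonzero by Lemma \ref{lem:constancy}, a contradiction. By Theorem \ref{thm:family}(1), all the $r_{f,\tau}$ are thus irreducible on every open subgroup.

\textbf{Step 3. Comparison on an open subgroup.} Enlarge the field $M_1$ of Lemma \ref{lem:traces} so that it trivializes $B[3]$. The image $\Gamma$ of $G_{M_1}$ acting on $V_f\oplus V_3B$ is then pro-$3$ and finitely ramified. Let $Z\subseteq\Gamma$ be the set of elements that have the same characteristic polynomial on $r_{f,\tau}$ and $r_{B,\tau}$ for every $\tau$. It is closed, contains $1$, and is stable under conjugation and powers.

Let $\fl$, $d$ and $Q$ be as in Lemma \ref{lem:traces}, and assume that $B$ has good reduction at $\fl$. The characteristic polynomial of $r_{B,\tau}(\Frob_\fl^d)$ is $\tau(Q')$, with $Q'\in E'[T]$ independent of $\tau$. Taking $\tau=\iota$ gives $Q'=Q$, so $\Frob_\fl^d\in Z$. Since $d$ is prime to $3$, the element $\Frob_\fl$ is a limit of powers of $\Frob_\fl^d$, and it lies in $Z$ as well. Corollary \ref{cor:density} gives $Z=\Gamma$. By Step 2, there are characters $\varepsilon_\tau$ of finite order such that, on $G_L$,
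\[r_{B,\tau}\simeq r_{f,\tau}\otimes\varepsilon_\tau.\]

\textbf{Step 4. The twists are trivial.} We have $\det r_{f,\tau}=\det r_{\cA_0,\tau}$. So at almost every prime, the determinants of Frobenius on $r_{B,\tau}$ and on $r_{f,\tau}$ are the images under $\tau$ of two elements of $E'$. These elements agree, as one sees by taking $\tau=\iota$. Hence $\varepsilon_\tau^2=1$.

Let $\fl\nmid N$ be a prime of $L$. The group $I_\fl$ acts on $V_f$ quasi-unipotently and through $P$. So the kernel $I'$ of this action has finite index, and the index is a power of $3$. The module $(V_3B)^{I'}$ is the Tate module of the special fiber of a N\'eron model, and is thus free over $E'\otimes\Q_3$. Its $\iota$-component has dimension $2$, so $I'$ acts trivially on all of $V_3B$. It follows that $\varepsilon_\tau$ is trivial on $I'$. Since it has order at most $2$, it is trivial on $I_\fl$.

Suppose that $\varepsilon=\varepsilon_\tau$ is nontrivial. We have just shown that $\fl_\varepsilon$ is defined. The same freeness shows that $B$ has good reduction at $\fl_\varepsilon$, since $r_{B,\iota}$ is unramified there by Lemma \ref{lem:constancy}. Let $a'\in E'$ and $a\in E^\times$ be the traces of Frobenius of $B$ and $\cA_0$ at $\fl_\varepsilon$. By Lemma \ref{lem:constancy}, we have $\iota(a')=\iota(a)$ and $\tau(a')=-\tau(a)$, which is impossible.

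All components of the two sides therefore agree on $G_L$. The two modules are isomorphic over $\Qb_3$, and hence over $\Q_3$.
\end{proof}

\section{Rational points}\label{sec:proof}

We now compare the abelian variety $B$ with a fiber of $\cA$ at the place $v_0$. In general, abelian varieties over a $3$-adic field with isomorphic $3$-adic Tate modules need not be isogenous. Property (3) of Theorem \ref{thm:family} rules out this failure. The underlying principle, that the ambiguity is governed by the centralizer of Frobenius, also appears in \cite{LV20}.

\begin{prop}\label{prop:isogeny}
Let $k/\Q_3$ be finite, and let $A$ and $B$ be $E$-abelian varieties over $k$. Assume that $r_{A,\tau}$ is irreducible for every $\tau:E\to\Qb_2$, and that there is an isomorphism $\theta:V_3A\to V_3B$ of $(E\otimes\Q_3)[G_k]$-modules. Then $A$ and $B$ are isogenous over $\overline k$.
\end{prop}

\begin{proof}
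The rational character group of the toric part of the semistable reduction of $A$ is an $E$-vector space. If it were nonzero, the toric part would give a $G_k$-stable line in each $r_{A,\tau}$. So $A$ has potentially good reduction. The same holds for $B$, since good reduction is detected by the $3$-divisible group \cite[Expos\'e IX, Section 5]{SGA7}. Choose a finite Galois extension $k'/k$ over which both have good reduction, with special fibers $\overline A$ and $\overline B$. Put
\[H=\operatorname{Hom}_E(\overline A,\overline B),\]
with homomorphisms taken in the isogeny category. The descent data on the N\'eron models give an $E$-linear action of $G=\Gal(k'/k)$ on $H$.

An element of $H^G$ induces a $G_k$-equivariant map $V_2A\to V_2B$, and the map $H\otimes\Q_2\to\operatorname{Hom}(V_2A,V_2B)$ is injective. The irreducibility hypothesis and Schur's lemma give $\dim_EH^G\leq1$.

By Tate's theorem \cite{Tat67}, $\theta$ comes from a quasi-isogeny of $3$-divisible groups over $\cO_{k'}$. By Tate's theorem over finite fields at the characteristic \cite{WM71}, its reduction $\overline\theta$ lies in $H\otimes\Q_3$. It is $G$-invariant because $\theta$ is defined over $k$. Therefore $H^G=Eh$ for some $h\neq0$, and $\overline\theta=ch$ with $c\in E\otimes\Q_3$. Since $\overline\theta$ is invertible, so is $c$.

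Thus the map of $3$-divisible groups induced by $h$ lifts to $\cO_{k'}$, namely to $c^{-1}\theta$. By the Serre--Tate theorem \cite[Theorem 1.2.1]{Kat81} and Grothendieck's existence theorem, a nonzero multiple of $h$ lifts to a homomorphism $A_{k'}\to B_{k'}$. It induces an isomorphism on $V_3$, so it is an isogeny.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:field}]
The case $F=K$ is trivial. We first treat transcendence degree $1$, and then glue the resulting valuations.

\textbf{Step 1. Transcendence degree $1$.} We show that the place $\psi=\psi_{v_0}|_F$ has residue field $K$. Let $R$ be the set of $g\in F$ such that $\psi_v(g)\neq\infty$ for every place $v\mid3$ of $L$, and $g\in\cO_{w_{\fl_\varepsilon}}\otimes\Q$ for every $\varepsilon$. This is a finite intersection of valuation rings of $F$. The valuation ring of $\psi$ is one of them, so it is a localization of $R$ \cite[Lemma 3.2.6]{EP05}. It therefore suffices to prove that $\psi(R)\subseteq K$.

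Suppose that $g\in R$ and $\alpha=\psi(g)\notin K$. There is $n_0\geq1$ such that $ng$ is admissible for every nonzero multiple $n$ of $n_0$. For such $n$, Theorem \ref{thm:motive} and Lemma \ref{lem:at3} give an $E'$-abelian variety $B_n$ over $K$ with
\[V_3B_n\simeq V_3(\cA_{n\alpha}\otimes_EE')\]
as $(E'\otimes\Q_3)[G_{L_{v_0}}]$-modules. Since $n\alpha\in W$, Proposition \ref{prop:isogeny} applies. Hence a power of $\cA_{n\alpha}$ is geometrically isogenous to $B_n$.

If $\alpha$ were transcendental over $K$, a power of the geometric generic fiber of $\cA$ would be isogenous to a constant abelian variety. Then $P$ would be finite, which it is not. So $\alpha$ is algebraic, and it has a conjugate $\alpha'\neq\alpha$ over $K$. The field $K(\alpha,\alpha')$ has finitely many roots of unity. After adding a suitable integer to $g$ and choosing $n_0$ again, we may thus assume that $\alpha/\alpha'$ is not one of them.

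As $B_n$ is defined over $K$, the same power of $\cA_{n\alpha'}$ is also isogenous to $B_n$ over $\Kb$. So $\cA_{n\alpha}$ and $\cA_{n\alpha'}$ are isogenous for every nonzero multiple $n$ of $n_0$. This contradicts Lemma \ref{lem:nonisogenous}.

\textbf{Step 2. Arbitrary transcendence degree.} Fix a prime $\fl\nmid3$ of $L$, and let $w$ be the restriction of $w_\fl$ to $F$. Note that Proposition \ref{prop:tame} holds in any transcendence degree. Put $\cO=\cO_w\otimes\Q$. This is a valuation ring of $F$ containing $K$, and we claim that its residue field is $K$.

For $g\in F\setminus K$, let $F_g$ be the algebraic closure of $K(g)$ in $F$. The extension $F/F_g$ is regular, so $F_g\Kb$ is algebraically closed in $\Omega$ and is therefore $3$-closed. By Step 1, $F_g$ has a $K$-rational valuation $u$. It suffices to show that $\cO\cap F_g=\cO_u$ for every $g$.

Both rings contain $K$, so they have rank at most $1$. If they differ, then $u$ and $w|_{F_g}$ are independent. Since $L/K$ is unramified at $\fl$, we can choose a uniformizer $\pi$ at $\fl$ in $K$. The approximation theorem gives $h\in F_g$ with residue $1$ at $u$ and with $w(h)=w(\pi)$. By Lemma \ref{lem:kummer}, $h=mh_1^3$ with $m\in K^\times$ and $h_1\in F_g$. Reducing at $u$ shows that $m$ is a cube in $K$. So $h$ is a cube, contrary to Proposition \ref{prop:tame}(1).

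\textbf{Step 3. Uniqueness.} Two distinct $K$-rational valuations of $F$ are incomparable. By weak approximation \cite[Theorem 3.2.7]{EP05}, there is $h\in F$ whose residue is $1$ at the first and a non-cube of $K$ at the second. Write $h=mh_1^3$ with $m\in K^\times$. The first residue shows that $m$ is a cube, and the second shows that it is not.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Omega$ be the maximal pro-$3$ extension of $\Kb(X)$, and let $F\subseteq\Omega$ be the fixed field of $s(G_K)$. Then $F/K$ is regular and $F\Kb=\Omega$ is $3$-closed. Let $u$ be the $K$-rational valuation of $F$ given by Theorem \ref{thm:field}. Since its residue field is $K$, it has a unique extension to $F\Kb$. This extension is stabilized by $s(G_K)$, so $u|_{K(X)}$ has the required property.

Conversely, let $\tilde u$ be a valuation of $\Omega$ that is stabilized by $s(G_K)$ and is $K$-rational on $K(X)$. Its residue field is $\Kb$, with the natural action of $s(G_K)$. So $\tilde u|_F$ is $K$-rational, and it equals $u$.
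\end{proof}

The same proof applies to any full formation $\mathcal C$ containing $\Z/3$, since the maximal pro-$\mathcal C$ extension of $\Kb(X)$ is then $3$-closed.

\begin{proof}[Proof of Corollary \ref{cor:points}]
Local parameters at a rational point embed $K(X)$ in an iterated Puiseux series field over $K$, whose absolute Galois group is $G_K$. This gives a section of $G_{K(X)}\to G_K$, so (1) implies (2). Passing to a quotient shows that (2) implies (3). If (3) holds, Theorem \ref{thm:main} gives a $K$-rational valuation of $K(X)$. Its center on the proper variety $X$ is a rational point.
\end{proof}

\begin{thebibliography}{SGA7}

\bibitem[Alp21]{Alp21} L. Alp\"oge, \emph{Modularity and effective Mordell I}, arXiv:2109.07917.

\bibitem[BD14]{BD14} C. Breuil and F. Diamond, \emph{Formes modulaires de Hilbert modulo $p$ et valeurs d'extensions entre caract\`eres galoisiens}, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014).

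\bibitem[BG19]{BG19} G. Baldi and G. Grossi, \emph{Finite descent obstruction for Hilbert modular varieties}, arXiv:1910.12303.

\bibitem[Bre24]{Bre24} G. Bresciani, \emph{On the birational section conjecture with strong birationality assumptions}, Invent. Math. 235 (2024).

\bibitem[Car86]{Car86} H. Carayol, \emph{Sur les repr\'esentations $\ell$-adiques associ\'ees aux formes modulaires de Hilbert}, Ann. Sci. \'Ec. Norm. Sup\'er. 19 (1986).

\bibitem[Cho26]{Cho26} D. Choi, \emph{Geometrically abelian sections on higher-dimensional varieties}, arXiv:2610.12344.

\bibitem[DG95]{DG95} H. Darmon and A. Granville, \emph{On the equations $z^m=F(x,y)$ and $Ax^p+By^q=Cz^r$}, Bull. London Math. Soc. 27 (1995).

\bibitem[EK98]{EK98} A. J. Engler and J. Koenigsmann, \emph{Abelian subgroups of pro-$p$ Galois groups}, Trans. Amer. Math. Soc. 350 (1998), 2473--2485.

\bibitem[Elk98]{Elk98} N. Elkies, \emph{Shimura curve computations}, Algorithmic Number Theory (ANTS-III), Springer, 1998.

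\bibitem[EP05]{EP05} A. J. Engler and A. Prestel, \emph{Valued Fields}, Springer, 2005.

\bibitem[EW10]{EW10} H. Esnault and O. Wittenberg, \emph{On abelian birational sections}, J. Amer. Math. Soc. 23 (2010), 713--724.

\bibitem[FW84]{FW84} G. Faltings, G. W\"ustholz et al., \emph{Rational Points}, Vieweg, 1984.

\bibitem[Hos10]{Hos10} Y. Hoshi, \emph{Existence of nongeometric pro-$p$ Galois sections of hyperbolic curves}, Publ. Res. Inst. Math. Sci. 46 (2010).

\bibitem[Hos14]{Hos14} Y. Hoshi, \emph{Conditional results on the birational section conjecture over small number fields}, Automorphic Forms and Galois Representations, Vol. 2, Cambridge Univ. Press, 2014.

\bibitem[HV11]{HV11} D. Helm and J. F. Voloch, \emph{Finite descent obstruction on curves and modularity}, Bull. London Math. Soc. 43 (2011).

\bibitem[Kat81]{Kat81} N. Katz, \emph{Serre--Tate local moduli}, Surfaces alg\'ebriques, Lecture Notes in Math. 868, Springer, 1981.

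\bibitem[Kis09]{Kis09} M. Kisin, \emph{Moduli of finite flat group schemes, and modularity}, Ann. of Math. 170 (2009).

\bibitem[Koe05]{Koe05} J. Koenigsmann, \emph{On the `section conjecture' in anabelian geometry}, J. Reine Angew. Math. 588 (2005).

\bibitem[LV20]{LV20} B. Lawrence and A. Venkatesh, \emph{Diophantine problems and $p$-adic period mappings}, Invent. Math. 221 (2020).

\bibitem[Pop10]{Pop10} F. Pop, \emph{On the birational $p$-adic section conjecture}, Compos. Math. 146 (2010), 621--637.

\bibitem[Pop17]{Pop17} F. Pop, \emph{The $\Z/p$ metabelian birational $p$-adic section conjecture for varieties}, Compos. Math. 153 (2017), 1433--1445.

\bibitem[Pop26]{Pop26} F. Pop, \emph{Generalizations and minimalistic refinements of the $t$-birational Section Conjecture}, arXiv:2604.26131.

\bibitem[PS17]{PS17} F. Pop and J. Stix, \emph{Arithmetic in the fundamental group of a $p$-adic curve}, J. Reine Angew. Math. 725 (2017).

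\bibitem[Rib76]{Rib76} K. Ribet, \emph{Galois action on division points of Abelian varieties with real multiplications}, Amer. J. Math. 98 (1976).

\bibitem[Rib92]{Rib92} K. Ribet, \emph{Abelian varieties over $\Q$ and modular forms}, Algebra and Topology 1992, KAIST, 1992.

\bibitem[Ser77]{Ser77} J.-P. Serre, \emph{Modular forms of weight one and Galois representations}, Algebraic Number Fields (Durham, 1975), Academic Press, 1977.

\bibitem[Ser89]{Ser89} J.-P. Serre, \emph{Lectures on the Mordell--Weil Theorem}, Vieweg, 1989.

\bibitem[Ser92]{Ser92} J.-P. Serre, \emph{Topics in Galois Theory}, Jones and Bartlett, 1992.

\bibitem[SGA7]{SGA7} A. Grothendieck, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique I}, Lecture Notes in Math. 288, Springer, 1972.

\bibitem[Sno09]{Sno09} A. Snowden, \emph{On two dimensional weight two odd representations of totally real fields}, arXiv:0905.4266.

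\bibitem[Ste26]{Ste26} B. Steklov, \emph{A $\GL_2$-characterization of the birational section conjecture over $\Q$}, arXiv:2612.15698.

\bibitem[Sti15]{Sti15} J. Stix, \emph{On the birational section conjecture with local conditions}, Invent. Math. 199 (2015).

\bibitem[Tat67]{Tat67} J. Tate, \emph{$p$-divisible groups}, Proceedings of a Conference on Local Fields, Springer, 1967.

\bibitem[WM71]{WM71} W. Waterhouse and J. Milne, \emph{Abelian varieties over finite fields}, Proc. Sympos. Pure Math. 20, Amer. Math. Soc., 1971.

\end{thebibliography}

\end{document}
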